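# Harmonic Spinors and the Dirac Spectrum of Spin$^r$ Manifolds

Claude

*Autonomous unpublished manuscript*

**Abstract.** We show that, on a closed connected spin manifold of dimension at least three, any finite part of the spectrum of the Dirac operator can be prescribed, multiplicities and kernel included. The only constraints are the index theorem and the symmetries of the spin representation. In particular, every such manifold has metrics with arbitrarily many linearly independent harmonic spinors, which proves the large kernel conjecture. We prove the same results for generalised spin$^r$ manifolds, where the auxiliary connection varies together with the metric.

*Mathematics Subject Classification:* 53C27; 58J50; 58J20

## 1 Introduction

Much of spin geometry consists of deducing properties of a manifold from spinors that solve a field equation. Parallel and Killing spinors are the classical instances. The spin$^r$ structures of Espinosa and Herrera [EH16] make such equations available without a spin structure. The cases $r=1,2,3$ are spin, spin$^{\mathbb C}$ and spin$^{\mathbb H}$ structures, and every oriented manifold is spin$^r$ for some $r$ [AM21]. Artacho and Hofmann [AH25] recently determined invariant spin$^r$ spinors on the projective spaces and showed how they encode Kähler and quaternionic Kähler geometry.

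The most basic field equation is the Dirac equation $D\psi=0$, whose solutions are the *harmonic spinors*. For this equation the question becomes:

> What does the number of harmonic spinors, or any finite part of the spectrum of $D$, say about the manifold?

The index theorem bounds the number of harmonic spinors from below. On a surface there is also an upper bound in terms of the genus [Hi74]. In higher dimensions no upper bound is expected. The *large kernel conjecture*, which grew out of the work of Hitchin [Hi74] and Bär [Bä96], asserts that $\dim\ker D_g$ is an unbounded function of $g$ on every closed spin manifold of dimension $n\ge3$. The closest earlier results known to us are the following.

- Hitchin [Hi74] proved unboundedness on $S^3$ using Berger metrics. This extends to the spheres $S^{4k+3}$; see [Bä96].
- Every closed spin manifold has a metric with a non-zero harmonic spinor if $n\equiv0,\pm1 \pmod 8$ [Hi74], if $n\equiv3\pmod4$ [Bä96], or if $n\ge6$ [CSS18].
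- The lower bound given by the index theorem is attained on connected spin manifolds [ADH09, ADH11], following [Ma97, BD02]. For twisted operators in low dimensions, see [An96, Ma97].
- Dahl [Da05] prescribed finitely many *simple* non-zero eigenvalues. For $n\equiv0,6,7\pmod8$, Nowaczyk [No16] found a metric with an eigenvalue of multiplicity at least two.

In this paper, we answer the question above in every dimension $n\geq 3$.

**Theorem.** *Let $M$ be a closed connected manifold of dimension $n\ge3$.*

1. *Fix a spin structure on $M$, a number $\Lambda>0$ and a finite multiset $S\subset(-\Lambda,\Lambda)$. There is a metric whose Dirac spectrum in $[-\Lambda,\Lambda]$, counted with complex multiplicities, equals $S$ if, and only if, $S$ satisfies the conditions of Table 1.*
2. *Fix a spin$^r$ structure on $M$, an odd $m$ and $k\in\mathbb N$. There are a metric and an auxiliary connection with at least $k$ linearly independent harmonic $m$-twisted spin$^r$ spinors. They can be chosen to agree with any given metric and connection outside any given ball.*

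| $n \bmod 8$ | $h_0$ | $d$ | Multiplicity of $\lambda\ne0$ | $S=-S$ required |
|---|---|---|---|---|
| 0 | $\lvert\hat A(M)\rvert$ | 2 | arbitrary | yes |
| 1 | $\alpha(M)$ | 2 | arbitrary | yes |
| 2 | $2\alpha(M)$ | 4 | even | yes |
| 3 | 0 | 2 | even | no |
| 4 | $\lvert\hat A(M)\rvert$ | 4 | even | yes |
| 5, 6 | 0 | 2 | arbitrary | yes |
| 7 | 0 | 1 | arbitrary | no |

**Table 1.** The multiplicity of $0$ must belong to $\{h_0,h_0+d,h_0+2d,\dots\}$. For $n\equiv1,2$, the number $\alpha(M)\in\{0,1\}$ is the mod 2 index.

The case $r=1$ of part (2) is the large kernel conjecture. Both parts follow from Theorem 4.1, which determines all possible finite parts of the spectrum for every $r$. That theorem also gives a new proof of the minimal kernel theorem of [ADH09] and extends it to spin$^r$ manifolds. For $r\ge2$ we vary the connection, and we make no claim about a fixed connection.

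The proof has three steps:

1. We show that rapid oscillations of the metric and the connection can imitate any zeroth-order term with the symmetries of the Dirac operator.
2. On a flat cylinder, we construct such a term whose kernel is large and stable under perturbation.
3. We insert the cylinder into $M$. A Borsuk–Ulam argument separates its zero modes from those forced by the index theorem.

The stability in step (2) is Arnold's transversality condition, which Colin de Verdière used to prescribe eigenvalues of the Laplacian [CdV87, CdV88]. Step (1) uses correctors, as in homogenisation theory. Its simplest case is related to the second-order spectral asymmetry on the $3$-torus computed in [DLV13], and produces the Dirac operators with skew torsion studied, for example, in [AF04].

## 2 Preliminaries

We refer to [LM89] for spin geometry and to [EH16, AM21, AH25] for spin$^r$ structures. Throughout, $n\ge3$.

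### 2.1 Spin$^r$ structures and Dirac operators

A spin$^r$ structure on an oriented Riemannian $n$-manifold is a lift $P$ of the frame bundle to
$$\mathrm{Spin}^r(n)=(\mathrm{Spin}(n)\times\mathrm{Spin}(r))/\langle(-1,-1)\rangle .$$
It has an auxiliary $\mathrm{SO}(r)$-bundle, and it determines a spin$^r$ structure with the same auxiliary bundle for every other metric. For odd $m$, the *$m$-twisted spinors* are the sections of the bundle associated with $\Sigma_n\otimes\Sigma_r^{\otimes m}$, where $\Sigma$ denotes the complex spin representation. A metric $g$ and an auxiliary connection $\theta$ define a Dirac operator on them.

To treat all $n$ and $r$ at once, we use the Clifford-linear version of this operator; compare [LM89, Section II.7]. Let $e_1,\dots,e_n$ and $\hat e_1,\dots,\hat e_r$ generate the real Clifford algebras $\mathrm{Cl}_n$ and $\mathrm{Cl}_r$, with squares $-1$. Put
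$$\mathcal A=\mathrm{Cl}_n\otimes\mathrm{Cl}_r^0 ,$$
graded by the first factor. The monomials $e_I\hat e_J$, with $|J|$ even, are declared orthonormal. Let $*$ be the anti-involution that changes the sign of each generator.

The group $\mathrm{Spin}^r(n)$ acts on $\mathcal A$ by left multiplication. The associated bundle $\mathbb S$ is a bundle of graded right $\mathcal A$-modules. Its Dirac operator $\mathfrak D=\mathfrak D_{g,\theta}$ is odd and self-adjoint. It is also *$\mathcal A$-linear*, meaning that it commutes with the right action. The Dirac operator on $1$-twisted spinors is
$$\mathfrak D\otimes1\quad\text{on}\quad\mathbb S\otimes_{\mathcal A}(\Sigma_n\otimes\Sigma_r).\tag{2.1}$$

### 2.2 Graded modules and the index

By a *module* we mean a finite-dimensional Euclidean graded right $\mathcal A$-module in which the two homogeneous parts are orthogonal and $x^*$ acts as the adjoint of $x$. Submodules are graded and isomorphisms are even. Every module is an orthogonal sum of irreducible ones, and it embeds in $\mathcal A^k$ for large $k$. Write $\Pi W$ for $W$ with the opposite grading, and put
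$$\mathcal H(W)=\{\text{odd self-adjoint $\mathcal A$-linear endomorphisms of }W\}.$$

An irreducible module $L$ is of exactly one of three types:

- (a) $\Pi L\not\cong L$;
- (b) $\Pi L\cong L$ and $\mathcal H(L)=0$;
- (c) $\mathcal H(L)\ne0$.

The *index* $\operatorname{ind}W$ records the difference of the multiplicities of $L$ and $\Pi L$ for each pair of type (a), and the multiplicity mod 2 of each $L$ of type (b). We call $W$ *null* if $\operatorname{ind}W=0$, and *reduced* if it contains no irreducible module of type (c) and no module of the form $L\oplus\Pi L$. Every module is the sum of a reduced and a null module. A reduced module is determined up to isomorphism by its index.

**Lemma 2.1.** *A module $W$ is null if, and only if, $\mathcal H(W)$ contains an involution. It is reduced if, and only if, $\mathcal H(W)=0$.*

*Proof.* A null module is a sum of modules $L\oplus\Pi L$ and irreducible modules of type (c). The former carry the involution exchanging the summands. On the latter, any non-zero element of $\mathcal H$ is invertible, and its sign is an involution.

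Conversely, let $\tau\in\mathcal H(W)$ be an involution and let $L\subset W$ be irreducible. Either $\tau L=L$, and $L$ is of type (c), or $L+\tau L\cong L\oplus\Pi L$. The orthogonal complement of $L+\tau L$ is $\tau$-invariant, so $W$ is null by induction.

For the second assertion, note that $W$ is reduced exactly when it has no non-zero null submodule. An involution of such a submodule extends by zero to $W$. Conversely, $(\ker a)^\perp$ is null for every $a\in\mathcal H(W)$. ∎

In particular, $\operatorname{ind}\ker a=\operatorname{ind}W$ for $a\in\mathcal H(W)$. The module $\mathcal A$ is null, since left multiplication by $e_1e_2e_3$ is an involution in $\mathcal H(\mathcal A)$.

On a closed manifold, the spectral subspace $E_\Lambda(\mathfrak D)$ for the interval $[-\Lambda,\Lambda]$ is a module. Its index does not depend on $\Lambda$. By continuity of spectral projections, it does not depend on $(g,\theta)$ either. We denote it by $\alpha(M)$.

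For $r=1$, the null modules are those that extend to $\mathrm{Cl}_{n+1}$, the new generator being the product of $\tau$ and the grading operator. Thus $\alpha(M)\in KO^{-n}(\mathrm{pt})$ is the usual invariant [ABS64, Hi74].

### 2.3 Some notation

A *potential* is a smooth endomorphism $V$ of $\mathbb S$ with $V(x)\in\mathcal H(\mathbb S_x)$ for all $x$. The space $\mathcal H(\mathcal A)$ consists of the left multiplications by odd self-adjoint elements. It therefore has the basis
$$e_I\hat e_J,\qquad |I|\text{ odd},\quad |J|\text{ even},\quad |I|+|J|\equiv3\pmod 4.\tag{2.2}$$

Let $T^2$ be the quotient of $\mathbb R^2$ by the lattice with basis $\gamma_1,\gamma_2$, and define $b_1,b_2$ by $\langle b_i,\gamma_j\rangle=2\pi\delta_{ij}$. We choose the lattice so that $|b_1|^2$, $|b_2|^2$ and $\langle b_1,b_2\rangle$ are linearly independent over $\mathbb Q$. Put
$$Y=T^2\times T^{n-3},\qquad Z=\mathbb R\times Y,$$
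with flat product metrics. The coordinates are $s=x_1$ on $\mathbb R$, $y=(x_2,x_3)$ on $T^2$, and $x_4,\dots,x_n$ on $T^{n-3}$.

We give $Z$ the spin structure that is antiperiodic along $\gamma_1$ and periodic along $\gamma_2$ and $T^{n-3}$. The auxiliary bundle and its connection are trivial. Spinors are then $\mathcal A$-valued functions that change sign along $\gamma_1$, and $\mathfrak D=\sum e_i\partial_i$. Their frequencies in the variable $y$ lie in
$$\Xi=\{(m_1+\tfrac12)b_1+m_2b_2:\ m_1,m_2\in\mathbb Z\}.$$
Note that $0\notin\Xi$, and that two elements of $\Xi$ of the same length agree up to sign.

A *flat cylinder* in a spin$^r$ manifold is a subset identified, together with all these data, with the product of an interval and $Y$. We use two standard facts about $\mathfrak D+V$, where $V$ is a compactly supported potential on a connected manifold which is compact apart from ends that are flat cylinders.

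- The operator is self-adjoint and Fredholm, because $\mathfrak D^2$ is uniformly positive on the ends.
- A non-zero solution does not vanish on any open set [Ar57].

Kernels are always taken in $L^2$, and $\mathrm{ev}_x$ denotes evaluation at $x$.

## 3 Dirac operators with potential

### 3.1 Potentials as limits of geometric operators

Two metrics with the same volume form have isometric spaces of $L^2$ spinors, once their orthonormal frame bundles are identified. We use this identification below.

**Proposition 3.1.** *Let $(M,g,\theta)$ be closed and contain an open flat cylinder $\Omega$. Let $V_t$ be a continuous family of potentials, with $t$ in a compact space and with supports in a fixed compact subset of $\Omega$. For every $\eta>0$, there is a continuous family $(g_t,\theta_t)$, equal to $(g,\theta)$ outside $\Omega$ and with the same volume form, such that*
$$\big\|(\mathfrak D_{g_t,\theta_t}-i)^{-1}-(\mathfrak D_{g,\theta}+V_t-i)^{-1}\big\|<\eta\qquad\text{for all }t.$$

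*Proof.* Continuity of families refers to the $C^\infty$ topology. All constructions below are continuous in $t$ and all estimates are uniform, so we omit $t$. We write $O(\lambda^{-c})$ for an operator $H^1\to L^2$ whose norm has that order as $\lambda\to\infty$.

*Step 1: a convergence criterion.* Let $A=\mathfrak D+V$, and let $A_\lambda$ be self-adjoint with domain $H^1$. Suppose that there are smooth endomorphisms $T_\lambda$, converging uniformly to the identity, with
$$A_\lambda T_\lambda=A+O(\lambda^{-1/2}).\tag{3.1}$$
Then $(A_\lambda-i)T_\lambda(A-i)^{-1}\to1$ in norm. Multiplying by $(A_\lambda-i)^{-1}$, which has norm at most one, gives $(A_\lambda-i)^{-1}\to(A-i)^{-1}$ in norm.

An *oscillating term* is a finite sum $R$ of terms $B\cos\lambda\varphi$ and $B\sin\lambda\varphi$. Here $B$ is a smooth endomorphism independent of $\lambda$ and compactly supported in $\Omega$. The function $\varphi$ is defined near $\operatorname{supp}B$, and $d\varphi$ is parallel and non-zero. Define $R^\sharp$ termwise by
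$$(B\cos\lambda\varphi)^\sharp=\frac{d\varphi\cdot B}{|d\varphi|^2}\sin\lambda\varphi,\qquad(B\sin\lambda\varphi)^\sharp=-\frac{d\varphi\cdot B}{|d\varphi|^2}\cos\lambda\varphi .$$
Since $d\varphi\cdot d\varphi=-|d\varphi|^2$, we have
$$\mathfrak D\circ R^\sharp=-\lambda R+O(1).\tag{3.2}$$

*Step 2: reduction to basic monomials.* Call a monomial in (2.2) *basic* if $(|I|,|J|)$ is $(3,0)$ or $(1,2)$. Order the monomials lexicographically by $(|J|,|I|)$. We claim that every non-basic monomial $\gamma=e_I\hat e_J$ in (2.2) satisfies
$$\mu\, e_i\,\nu=-\gamma$$
for some $i$, where $\nu$ is basic and $\pm\mu$ is an earlier monomial in (2.2).

If $|J|\ge2$, take $a\neq b$ in $J$ and $\nu=e_j\hat e_a\hat e_b$. Here $i\ne j$ are both in $I$ if $|I|\ge3$, and both outside $I$ if $|I|=1$. If $J=\varnothing$, then $|I|\ge7$, and we take $\nu=e_je_ke_l$ with $i,j,k,l\in I$ distinct. In each case $\mu=-\gamma(e_i\nu)^{-1}$ is as claimed. Taking adjoints gives $\nu e_i\mu=\gamma$.

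Let $f$ be a function supported in a small ball in $\Omega$, and let $\chi$ be a cut-off function in that ball with $\chi f=f$. Put
$$R_1=f\mu\cos\lambda x_i+\chi\nu\sin\lambda x_i .$$
This is a potential, and
$$R_1R_1^\sharp=f\gamma+R_2,\qquad R_2=\tfrac12\big(f^2\mu e_i\mu-\chi^2\nu e_i\nu\big)\sin2\lambda x_i .$$
For any fixed potential $V'$, equation (3.2) gives
$$\big(\mathfrak D+V'+\lambda^{1/2}R_1\big)\big(1+\lambda^{-1/2}R_1^\sharp+\lambda^{-1}R_2^\sharp\big)=\mathfrak D+V'+f\gamma+O(\lambda^{-1/2}).$$
By Step 1, we may replace $f\gamma$ by $\lambda^{1/2}R_1$, at the cost of an arbitrarily small change in the resolvent.

Using a partition of unity, we eliminate the non-basic monomials in this way, in decreasing order. After finitely many replacements, $V$ involves only basic monomials. The terms in $e_j\hat e_a\hat e_b$ are exactly those produced by a change of auxiliary connection, which we now make. What remains is a finite sum
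$$\sum_\beta f_\beta\, e_{a_\beta}e_{b_\beta}e_{c_\beta},$$
where each $f_\beta$ is supported in a small ball and $a_\beta,b_\beta,c_\beta$ are distinct.

*Step 3: three-forms.* Choose distinct numbers $\kappa_\beta>0$ and cut-off functions with $\chi_\beta f_\beta=f_\beta$. Omitting the subscript $\beta$ from $a,b,c$, put
$$\varphi_\beta=\kappa_\beta x_a,\qquad S_\beta=f_\beta(E_{bb}-E_{cc}),\qquad S'_\beta=\frac{2\chi_\beta}{\kappa_\beta}(E_{bc}+E_{cb}),$$
where the $E_{jk}$ are the matrix units. Set
$$h=\lambda^{-1/2}\sum_\beta\big(S_\beta\cos\lambda\varphi_\beta+S'_\beta\sin\lambda\varphi_\beta\big),\qquad Q=\exp h .$$
Let $g_\lambda$ be the metric for which the vector fields $X_j=\sum_kQ_{jk}\partial_k$ are orthonormal. As $h$ is traceless, the volume form is unchanged.

In this frame, Koszul's formula gives the Dirac operator as
$$\sum_je_j\Big(X_j+\tfrac12\operatorname{div}X_j\Big)+\frac18\sum_{j,k,l\text{ distinct}}g_\lambda([X_j,X_k],X_l)\,e_je_ke_l,\tag{3.3}$$
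plus the term of the auxiliary connection. The latter differs by $O(\lambda^{-1/2})$ from its value for $g$. The same is true of $\sum e_jX_j$. We examine the other two terms, using that $h$ has size $\lambda^{-1/2}$ and $\partial h$ has size $\lambda^{1/2}$.

First,
$$\operatorname{div}X_j=\sum_k\partial_k\big(h+\tfrac12h^2\big)_{jk}+O(\lambda^{-1/2}).$$
The contribution of $h$ is $O(\lambda^{-1/2})$, because $S_\beta$ and $S'_\beta$ annihilate $d\varphi_\beta$. That of $h^2$ is an oscillating term plus $O(\lambda^{-1})$.

Second, the cubic term of (3.3) equals $\frac14\sum(X_j(Q)Q^{-1})_{kl}\,e_je_ke_l$, summed over distinct indices. Only the skew-symmetric part of $X_j(Q)Q^{-1}$ contributes, and this part is $\frac12[h,\partial_jh]+O(\lambda^{-1/2})$. In $[h,\partial_jh]$, products of two different summands of $h$ are oscillating up to $O(\lambda^{-1})$, since $d\varphi_\beta\pm d\varphi_{\beta'}\ne0$. Up to the same error, the summand $\beta$ by itself contributes
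$$\delta_{ja}\,\kappa_\beta[S_\beta,S'_\beta]=4\delta_{ja}f_\beta(E_{bc}-E_{cb}).$$
This adds $f_\beta e_ae_be_c$ to (3.3).

Thus the Dirac operator of $g_\lambda$ is $A_\lambda=\mathfrak D+V+R+O(\lambda^{-1/2})$, where $R$ is oscillating and the error is a first-order differential operator with coefficients of size $\lambda^{-1/2}$. By (3.2), condition (3.1) holds with $T_\lambda=1+\lambda^{-1}R^\sharp$. Taking $\lambda$ large completes the proof. ∎

### 3.2 Potentials with large kernel

For $f\in C_c^\infty(\mathbb R)$ and $\kappa>0$, consider the Zakharov–Shabat system
$$p'=\kappa p-fq,\qquad q'=fp-\kappa q.\tag{3.4}$$
We call $\kappa$ *resonant* for $f$ if this system has a non-zero $L^2$ solution. Such a solution is unique up to scale.

**Lemma 3.2.** *Let $K\subset(0,\infty)$ have finitely many points in each bounded interval, and let $\kappa_1,\dots,\kappa_k\in K$ be distinct. There is $f\in C_c^\infty(\mathbb R)$ whose resonant values in $K$ are exactly $\kappa_1,\dots,\kappa_k$.*

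*Proof.* The polar angle $\vartheta$ of $(p,q)$ satisfies
$$\vartheta'=f-\kappa\sin2\vartheta.$$
Resonance means that the solution with $\vartheta=0$ to the left of $\operatorname{supp}f$ has $\vartheta\equiv\pi/2\pmod\pi$ to its right. If $\kappa>\sup|f|$, this solution remains in $[-\pi/4,\pi/4]$, so $\kappa$ is not resonant.

We first produce one resonance at a time. Fix $0<w\le1/\max\kappa_j$ and a smooth non-decreasing function $\vartheta_0$ equal to $0$ for $s\le0$ and to $\pi/2$ for $s\ge w$. Put
$$f_j=\vartheta_0'+\kappa_j\sin2\vartheta_0\ge0.$$
Then $\kappa_j$ is resonant for $f_j$. For another value $\kappa$, the difference $u=\vartheta-\vartheta_0$ satisfies an equation
$$u'=c(s)u+(\kappa_j-\kappa)\sin2\vartheta_0,\qquad u(0)=0,$$
so $u(w)$ has the strict sign of $\kappa_j-\kappa$. If $\kappa>\kappa_j$, then $0\le\vartheta(w)<\pi/2$. If $\kappa<\kappa_j$, then $|u'|\le2\kappa_j$ and hence $0<u(w)<\pi$. Thus $\kappa_j$ is the only resonant value for $f_j$.

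Now put
$$f(s)=\sum_{j=1}^k(1+t_j)f_j(s-j\ell),\qquad t\in[-\varepsilon,\varepsilon]^k,$$
with $\ell$ large. The function $f$ is bounded independently of $\ell$, so only a fixed finite subset $K_0\subset K$ can contain resonant values. Choose $\varepsilon$ so small that no element of $K_0\setminus\{\kappa_j\}$ is resonant for $(1+t_j)f_j$.

Between the supports of the summands, the flow attracts every angle other than $\pi/2$ to $0$, modulo $\pi$. The backward flow attracts every angle other than $0$ to $\pi/2$. It follows that, for large $\ell$, no element of $K_0\setminus\{\kappa_1,\dots,\kappa_k\}$ is resonant.

For $\kappa=\kappa_j$, it follows in the same way that the solution decaying at $-\infty$ enters $[j\ell,j\ell+w]$ with angle tending to $0$. The solution decaying at $+\infty$ leaves this interval with angle tending to $\pi/2$. Both limits, as $\ell\to\infty$, are uniform in $t$. Let $\Theta_j(t)$ be the difference of the angles of these two solutions at $j\ell+w$.

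The function $\Theta_j$ is continuous. Its limit as $\ell\to\infty$ depends only on $t_j$, is strictly increasing, and vanishes at $t_j=0$. For large $\ell$, therefore, $\Theta_j$ has opposite signs on the faces $t_j=\pm\varepsilon$. By the Poincaré–Miranda theorem, all the $\Theta_j$ vanish at some $t$. ∎

**Proposition 3.3.** *For every $k\geq1$, there is $f\in C_c^\infty(\mathbb R)$ such that the kernel $W_1$ of $\mathfrak D+f(s)e_1e_2e_3$ on $Z$ has the following properties:*

1. *$W_1\cong\mathcal A^k$.*
2. *If $P_1$ is the orthogonal projection onto $W_1$, then every element of $\mathcal H(W_1)$ equals $P_1VP_1$ for some compactly supported potential $V$.*

*Proof.* Choose pairwise non-parallel $\xi_1,\dots,\xi_k\in\Xi$ with $|\xi_{j+1}|>2|\xi_j|$. Apply Lemma 3.2 to $K=\{|\xi|:\xi\in\Xi\}$ and $\kappa_j=|\xi_j|$.

The operators $\sum_{i\le3}e_i\partial_i+fe_1e_2e_3$ and $\sum_{i\ge4}e_i\partial_i$ anticommute. Hence each of them annihilates $W_1$, and elements of $W_1$ are independent of $x_4,\dots,x_n$. After complexification, $e^{i\xi\cdot y}u(s)$ is a solution exactly when
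$$u'=\big(|\xi|\sigma_\xi+f\,\mathsf j\big)u,\qquad\text{where}\quad\sigma_\xi=ie_1\xi/|\xi|,\quad\mathsf j=-e_2e_3 .$$
We have $\sigma_\xi^2=1$, $\mathsf j^2=-1$ and $\sigma_\xi\mathsf j=-\mathsf j\sigma_\xi$. Let $F_\xi\subset\mathcal A\otimes\mathbb C$ be the $+1$-eigenspace of $\sigma_\xi$. In the splitting $F_\xi\oplus\mathsf jF_\xi$, the equation is (3.4) with $\kappa=|\xi|$, tensored with $F_\xi$.

Consequently,
$$W_1\otimes\mathbb C=\bigoplus_{\xi\in\{\pm\xi_1,\dots,\pm\xi_k\}}W_\xi .$$
To the left of $\operatorname{supp}f$, evaluation on $W_\xi$ has the form
$$\mathrm{ev}_x=e^{|\xi|s}e^{i\xi\cdot y}w_\xi,$$
where $w_\xi\colon W_\xi\to F_\xi$ is an isomorphism. As $F_\xi\oplus F_{-\xi}=\mathcal A\otimes\mathbb C$, evaluation at one point identifies the real part of $W_\xi\oplus W_{-\xi}$ with $\mathcal A$. This proves (1).

For (2), let $a\in\mathcal H(W_1)$ be orthogonal to every $P_1VP_1$ for the trace form. The endomorphism $a(x)=\mathrm{ev}_x\,a\,\mathrm{ev}_x^*$ is itself a potential, and
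$$\operatorname{tr}(P_1VP_1\,a)=\int_Z\operatorname{tr}\big(V(x)a(x)\big)\,dx.$$
Taking $V$ to be a cut-off of $a(x)$ shows that $a(x)\equiv0$. Write $a_{\xi\zeta}\colon W_\zeta\to W_\xi$ for the blocks of $a$. To the left of $\operatorname{supp}f$, we obtain
$$\sum_{\xi,\zeta}e^{(|\xi|+|\zeta|)s}\,e^{i(\xi-\zeta)\cdot y}\;w_\xi a_{\xi\zeta}w_\zeta^*=0.$$

By the choice of the $\xi_j$, the number $|\xi|+|\zeta|$ determines the unordered pair $\{|\xi|,|\zeta|\}$. The only pairs with the same exponential factor as $(\xi,\zeta)$ are therefore $(\xi,\zeta)$ and $(-\zeta,-\xi)$.

If these pairs coincide, then $a_{\xi\zeta}=0$. Otherwise $\xi$ and $-\zeta$ point in different directions, so $\sigma_\xi-\sigma_{-\zeta}$ is invertible and $F_\xi\cap F_{-\zeta}=0$. The two terms have images in $F_\xi$ and $F_{-\zeta}$ respectively, so both vanish. Hence $a=0$. ∎

### 3.3 Potentials with minimal kernel

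**Proposition 3.4.** *Let $X$ be a connected spin$^r$ manifold which is compact apart from an end that is a flat cylinder, and let $U$ be a ball in this end. There is a potential $V_0$, compactly supported in $U$, such that $\ker(\mathfrak D+V_0)$ is reduced.*

*Proof.* Choose $V_0$ so that $W=\ker(\mathfrak D+V_0)$ has the least possible dimension. Let $P_0$ be the projection onto $W$. Let $G$ be the inverse of $\mathfrak D+V_0$ on $W^\perp$, extended by zero.

For a small potential $V$ supported in $U$, the kernel of $\mathfrak D+V_0+V$ is isomorphic to that of the endomorphism
$$P_0VP_0-P_0V(1+GV)^{-1}GVP_0$$
of $W$. By minimality, this endomorphism vanishes. Its linear and quadratic terms give
$$P_0VP_0=0,\qquad P_0(V_1GV_2+V_2GV_1)P_0=0\tag{3.5}$$
for all potentials $V,V_1,V_2$ supported in $U$. By the first identity and Lemma 2.1, the module $\mathrm{ev}_x(W)$ is reduced for every $x\in U$.

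By unique continuation, $\mathrm{ev}_x$ is injective on any given irreducible submodule of $W$ for all $x$ in a dense open set. Hence $W$ contains no module of type (c), and no $L\oplus\Pi L$ with $L$ of type (a). It remains to exclude that $W$ contains $L\oplus L$ with $L$ of type (b).

Suppose that it does. Then $n\ge5$. Indeed, for $n=3$, right multiplication by $e_1e_2e_3$ belongs to $\mathcal H(L)$. For $n=4$, the product of the grading operator and right multiplication by $e_1e_2e_3e_4$ acts on $L$ by a sign, which distinguishes $L$ from $\Pi L$.

Let $\mathbb S_x^L$ be the $L$-isotypic part of $\mathbb S_x$. On a dense open set $U'\subset U$, the module $I_x=\mathrm{ev}_x(W)\cap\mathbb S_x^L$ is irreducible and depends continuously on $x$. Let $N_x$ be its orthogonal complement in $\mathbb S_x^L$. Each irreducible summand of $N_x$ is the image of an odd $\mathcal A$-linear map $b$ defined on $I_x$, and $b+b^*\in\mathcal H(\mathbb S_x)$. Thus the span of $\mathcal H(\mathbb S_x)I_x$ contains $N_x$.

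Fix $x\in U'$. As $L$ occurs twice in $W$, some submodule $L'\cong L$ of $W$ is annihilated by $\mathrm{ev}_x$. For $z$ in a dense open subset of $U'$, we have $\mathrm{ev}_z(L')=I_z$. Let $V_1$ and $V_2$ in (3.5) concentrate at $x$ and at such a point $z$. For $\psi\in L'$ and $\psi'\in W$, one of the two terms vanishes because $\psi(x)=0$. The other gives
$$\big\langle G(x,z)V_2(z)\psi(z),\,V_1(x)\psi'(x)\big\rangle=0.$$
Therefore $G(x,z)N_z\perp N_x$.

Locally, $G$ is a classical pseudodifferential operator of order $-1$ with the principal symbol of $\mathfrak D^{-1}$. So, as $z\to x$ with limiting direction $v$, the kernel $|x-z|^{n-1}G(x,z)$ converges to a non-zero multiple of Clifford multiplication by $v$. Clifford multiplication preserves $\mathbb S^L_x$, because $\Pi L\cong L$. We conclude that
$$v\cdot N_x\subset I_x\qquad\text{for all }v\in T_xX.$$

If $N_x=0$, then left multiplication by $e_1e_2e_3$ is a non-zero element of $\mathcal H(I_x)$, contrary to type (b). If $N_x\ne0$, then every $v\ne0$ exchanges $N_x$ and $I_x$. Hence $\mathrm{Cl}_n^0$ acts on $I_x$ through the division algebra of its even $\mathcal A$-linear endomorphisms. The involution $e_1e_2e_3e_4$ must then act as $\pm1$. This is impossible, because it anticommutes with $e_4e_5$. ∎

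## 4 Prescribing the spectrum

We now come to the general result. Its hypothesis on the index is necessary, by Section 2.2.

**Theorem 4.1.** *Let $M$ be a closed connected manifold of dimension $n\ge3$ with a spin$^r$ structure. Let $W$ be a module with $\operatorname{ind}W=\alpha(M)$, let $a\in\mathcal H(W)$, and let $\Lambda>\|a\|$. Then there are a metric $g$, an auxiliary connection $\theta$, and an isomorphism*
$$E_\Lambda(\mathfrak D_{g,\theta})\cong W$$
*under which $\mathfrak D_{g,\theta}$ corresponds to $a$. Moreover, one can achieve $\ker\mathfrak D_{g,\theta}\cong W$ by changing any given metric and connection only inside a given ball.*

### 4.1 Inserting the cylinder

The torus $T^{n-2}$ embeds in $\mathbb R^{n-1}$. Hence any ball in $M$ contains a copy of $D^2\times T^{n-2}$. Over the ball we trivialise the auxiliary bundle, so that the spin$^r$ structure comes from a spin structure.

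On the boundary torus, this spin structure is antiperiodic along the meridian $\gamma_1=\partial D^2$. After adding $\gamma_1$ to some of the longitudes, it is periodic along all of them. We can thus identify the boundary torus with $Y$.

Attaching half-infinite flat cylinders to the two sides of $Y$ gives connected manifolds $X_-$ and $X_+$.

- The inner one is $X_-=((C\times\mathbb R)/\mathbb Z)\times T^{n-3}$. Here $C$ is a rotationally symmetric plane with non-negative curvature and a cylindrical end, and $\mathbb Z$ acts by a screw motion chosen so that the end has cross-section $Y$. We use the trivial auxiliary connection. By the Lichnerowicz formula, an $L^2$ harmonic spinor on $X_-$ is parallel, and hence zero.
- On the outer one, $X_+$, we keep the given metric and connection outside the ball. Proposition 3.4 provides a potential $V_0$, supported in the end, whose kernel $W_0$ is reduced.

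Fix $k\ge1$, and take $f$ and $W_1\cong\mathcal A^k$ from Proposition 3.3. Let $B_\rho\subset\mathcal H(W_1)$ be the closed ball of radius $\rho$ for the operator norm.

**Lemma 4.2.** *There are $\rho>0$ and a continuous family $(g_t,\theta_t)$ on $M$, for $t\in B_\rho$, which agrees with the given data outside the ball and has the following property. There is a continuous family of isometric module embeddings $u_t\colon W_0\oplus W_1\to L^2(\mathbb S)$ such that:*

1. *The image of $u_t$ is a spectral subspace of $\mathfrak D_{g_t,\theta_t}$ containing $E_\rho(\mathfrak D_{g_t,\theta_t})$.*
2. *The operator $h_t=u_t^*\mathfrak D_{g_t,\theta_t}u_t$ satisfies $\|h_t-0\oplus t\|<\rho/8$.*

*Proof.* Choose $\delta>0$ so that the non-zero spectra of the three operators on $X_-$, $Z$ and $X_+$ avoid $(-4\delta,4\delta)$. Join the compact parts of $X_-$ and $X_+$ by $[-\ell,\ell]\times Y$. The result is $M$, with data changed only in the ball. Let $A$ be its Dirac operator with the potential $fe_1e_2e_3+V_0$, where $V_0$ stays at a fixed distance from the compact part of $X_+$. Below, $o(1)$ refers to $\ell\to\infty$, and constants do not depend on $\ell$.

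Choose functions with $\chi_-^2+\chi_0^2+\chi_+^2=1$, subordinate to the three pieces. We require that $\chi_0=1$ for $|s|\le\ell/3$, that $\chi_0=0$ for $|s|\geq2\ell/3$, and that all derivatives are $O(1/\ell)$. Put
$$\Phi(w_0,w_1)=\chi_+w_0+\chi_0w_1.$$
Then $\Phi^*\Phi=1+o(1)$ and $\|A\Phi\|=o(1)$. If $\psi$ is orthogonal to the image of $\Phi$, then each $\chi_i\psi$ is orthogonal to the kernel on its piece. Therefore
$$\|A\psi\|^2=\sum_i\|A(\chi_i\psi)\|^2-\sum_i\|d\chi_i\cdot\psi\|^2\ge(16\delta^2-o(1))\|\psi\|^2 .$$
By the min–max principle, $A$ has exactly $\dim(W_0\oplus W_1)$ eigenvalues in $(-3\delta,3\delta)$, and they are $o(1)$.

By Proposition 3.3, there is a linear map $t\mapsto V_t$ into compactly supported potentials on $Z$ with $P_1V_tP_1=t$. For large $\ell$, we have $\Phi^*V_t\Phi=0\oplus t$. Put $A_t=A+V_t$.

Let $\rho$ be small compared with $\delta$, and let $t\in B_\rho$. Then $A_t$ has the same number of eigenvalues in $(-2\delta,2\delta)$, all of size $O(\rho)+o(1)$. Let $P_t$ be the corresponding spectral projection, and put
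$$u_t=P_t\Phi(\Phi^*P_t\Phi)^{-1/2},\qquad h_t=u_t^*A_tu_t.$$
Since $\|(1-P_t)\Phi\|\le\|A_t\Phi\|/(2\delta)$, the difference $z_t=u_t-\Phi$ is $O(\rho)+o(1)$. Using $A_tu_t=u_th_t$, we find
$$h_t=\Phi^*A_t\Phi+(A_t\Phi)^*z_t+z_t^*u_th_t=0\oplus t+O(\rho^2)+o(1).$$
Taking first $\rho$ small and then $\ell$ large gives (1) and (2) for the family $A_t$.

Finally, apply Proposition 3.1 to this family. Norm convergence of resolvents implies norm convergence of continuous compactly supported functions of the operators. Both $P_t$ and $A_tP_t$ are such functions, because the spectrum avoids $\delta\le|\lambda|<2\delta$. So, for small $\eta$, the same formulas define $u_t$ and $h_t$ for $\mathfrak D_{g_t,\theta_t}$, and (1) and (2) persist. ∎

### 4.2 Proof of Theorem 4.1

Since $W_1$ is null, Lemma 4.2 shows that $\operatorname{ind}W_0=\alpha(M)$. As $\operatorname{ind}\ker a=\alpha(M)$ as well, the reduced part of $\ker a$ is isomorphic to $W_0$. We may therefore write
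$$(W,a)=(W_0\oplus W',\,0\oplus a'),$$
with $W'$ null.

Put $N=1+\dim\operatorname{Hom}_{\mathbb R}(W',W_0)$. Choose $k$ so large that
$$W_1=(W'\otimes\mathbb R^N)\oplus W''$$
for some module $W''$. This module is null. Let $\tau'\in\mathcal H(W')$ and $\tau''\in\mathcal H(W'')$ be involutions. Take the family of Lemma 4.2 for this $k$. Since $\mathcal H(W_0)=0$, we have
$$h_t=\begin{pmatrix}0&b_t\\ b_t^*&c_t\end{pmatrix},\qquad\|b_t\|<\rho/8,\qquad\|c_t-t\|<\rho/8 .$$

Put $\varepsilon=\rho/(4\Lambda)$. For a unit vector $v\in\mathbb R^N$, let $\pi_v$ be the projection onto $\mathbb Rv$, and define $\iota_v\colon W'\to W_1$ by $\iota_v(w)=w\otimes v$. Set
$$T_v=\Big(\varepsilon a'\otimes\pi_v+\frac\rho2\,\tau'\otimes(1-\pi_v)\Big)\oplus\frac\rho2\,\tau''\ \in\mathcal H(W_1).$$
We claim that there is a pair $(t,v)$ with
$$c_t=T_v,\qquad b_t\iota_v=0.\tag{4.1}$$

Indeed, $T_v$ is even in $v$ and $\iota_v$ is odd. Hence $(c_t-T_v,\,b_t\iota_v)$ is a section of a vector bundle over $B_\rho\times\mathbb{RP}^{N-1}$. This bundle is the sum of the trivial bundle with fibre $\mathcal H(W_1)$ and $N-1$ copies of the tautological line bundle.

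We have $\|c_t-T_v-t\|<\rho$. So, over $\partial B_\rho\times\mathbb{RP}^{N-1}$, the section is homotopic to $(t,0)$ through nowhere vanishing sections. Its relative mod 2 Euler class is then the product of the top-degree generators of $H^*(B_\rho,\partial B_\rho;\mathbb Z_2)$ and $H^*(\mathbb{RP}^{N-1};\mathbb Z_2)$. This product is non-zero, so the section has a zero. This proves the claim.

Fix a solution of (4.1). The submodule $\iota_vW'$ is invariant under $h_t$, which acts on it as $\varepsilon a'$. Note that $\|\varepsilon a'\|<\rho/4$.

On the orthogonal complement, $h_t$ differs by less than $\rho/8$ from an operator with kernel $W_0$ whose other eigenvalues are $\pm\rho/2$. Its spectral subspace there for $[-\rho/4,\rho/4]$ is thus isomorphic to $W_0$, as one sees by scaling $b_t$ to zero. Since $\mathcal H(W_0)=0$, the operator $h_t$ vanishes on this subspace. Altogether,
$$\big(E_{\rho/4}(\mathfrak D_{g_t,\theta_t}),\ \mathfrak D_{g_t,\theta_t}\big)\cong(W,\varepsilon a).$$
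Replacing $g_t$ by $\varepsilon^2g_t$ divides the Dirac operator by $\varepsilon$, which proves the first assertion. For the second, take $a=0$ and do not rescale. ∎

### 4.3 Classical and twisted spinors

It remains to deduce the theorem stated in the introduction. By (2.1), a pair $(W,a)$ corresponds to the operator $a\otimes1$ on $W\otimes_{\mathcal A}(\Sigma_n\otimes\Sigma_r)$.

*Proof of part (2).* Apply the last assertion of Theorem 4.1 to $W=W_0\oplus\mathcal A^k$. The space of harmonic $1$-twisted spinors then has dimension at least $k\dim(\Sigma_n\otimes\Sigma_r)$. The representation $\Sigma_r$ is self-dual, so it is a summand of $\Sigma_r^{\otimes m}$ for every odd $m$. Harmonic $1$-twisted spinors therefore give harmonic $m$-twisted spinors. ∎

*Proof of part (1).* Let $r=1$. A module $W$ contributes the complex dimension
$$c(W)=2^{\lfloor n/2\rfloor-n}\dim_{\mathbb R}W.$$
The classification of graded Clifford modules ([ABS64], [LM89, Sections I.5 and I.9]) gives the following.

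- For $n\equiv0,4\pmod8$, there is one pair of irreducible modules, of type (a).
- For $n\equiv1,2\pmod 8$, there is one irreducible module, of type (b).
- For all other $n$, there is one irreducible module, of type (c).

An irreducible module has $c=1$ for $n\equiv0,1,7\pmod 8$, and $c=2$ otherwise. Hence the null modules are the multiples of a single module, for which $c$ is the number $d$ in Table 1. By the index theorem, the reduced module of index $\alpha(M)$ has $c=h_0$. This gives the possible multiplicities of $0$.

Suppose that $n\not\equiv3\pmod4$. Then the Dirac spectrum is symmetric [Gi09, Section 1.3]. Each eigenspace of $a^2$ with eigenvalue $\lambda^2>0$ is a null module, and every null module can occur. So the possible multiplicities of $\lambda$ and $-\lambda$ are equal and run through the multiples of $d/2$.

Suppose that $n\equiv3\pmod4$. Then $\omega=e_1\cdots e_n$ is a central odd self-adjoint involution, and it acts on $\Sigma_n$ as $\pm1$. The eigenspaces of $a\omega$ are submodules, and they can be chosen arbitrarily for the non-zero eigenvalues. Each contributes a single eigenvalue of $a\otimes1$, whose multiplicity is any multiple of $d$.

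These are the conditions of Table 1, and Theorem 4.1 realises every multiset that satisfies them. ∎
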